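# Crossing Probabilities, Modular Symbols and Braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cardy's crossing probability is an integral of the modular form $\eta^4$. Kleban and Zagier asked what the transformation $\tau\to\tau+1$ means for percolation, and whether it can be established without knowing the formula. We answer both questions for the triangular lattice. For complex $\tau$, Cardy's function is the mean value of a random modular symbol, defined by percolation on a torus. This is the four-point case of a general theorem: for any even number of disorders, in the bulk or on the boundary, the expected Kauffman bracket of the interfaces converges to the analytic continuation of the crossing probabilities of a polygon. Braid symmetry holds exactly on the lattice, and we show that, together with holomorphy, it determines these probabilities for every polygon.

## 1. Introduction

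Cardy's formula [Ca], proved by Smirnov [Sm] for site percolation on the triangular lattice, gives the limiting probability that a critical cluster joins the vertical sides of a rectangle of aspect ratio $r$. By an observation of Ziff [Zi], this probability is $\Pi(ir)$, where
$$\Pi(\tau)=\frac{2^{7/3}\pi^2}{i\sqrt3\,\Gamma(1/3)^3}\int_\tau^{i\infty}\eta(w)^4\,dw \tag{1}$$
and $\eta$ is the Dedekind function. With $\zeta=e^{\pi i/3}$ one has
$$\Pi(-1/\tau)=1-\Pi(\tau),\qquad \Pi(\tau+1)=\zeta\,\Pi(\tau). \tag{2}$$
Kleban and Zagier [KZ] showed that two equations of this kind, with decay at infinity, already determine $\Pi$. The first is the duality of percolation. For the second they could find no interpretation, and they asked for an a priori argument.

We give a percolation quantity on which the modular group visibly acts. Color the sites of a triangular lattice on a torus of modulus $\tau$ by fair coins, subject to the rule that $z$ and $-z$ have opposite colors. The interfaces through the half-periods must wind around the torus, and their direction is a random cusp $s\in\mathbb Q\cup\{\infty\}$. The integral (1) taken from $s$ is a modular symbol, with value $\Pi(s)\in\mathbb Z[\zeta]$. We prove that in the scaling limit
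$$\mathbb E\,[\Pi(s)]=\Pi(\tau). \tag{3}$$
In a rectangle the interfaces have only two possible directions, $s=\infty$ and $s=0$. There $\Pi$ takes the values $0$ and $1$, so its mean is a crossing probability. On the torus every direction is possible, and $\tau\to\tau+1$ is a change of basis.

Equation (3) is the simplest case of our main result, Theorem 2. Let $n$ interfaces end at $2n$ arbitrary points of a domain or of a flat sphere. They form a random tangle. We show that its expected Kauffman bracket converges to one holomorphic function of the $2n$ points, the same for all these surfaces. When the points are on the boundary, this function is the list of crossing probabilities of a $2n$-gon.

Our starting point is the proof of Cardy's formula by Khristoforov and Smirnov [KS], in which three endpoints lie on the boundary and one in the bulk. A formula with two bulk points was found by Khristoforov, Skopenkov and Smirnov [KSS]. For boundary points, the crossing probabilities of polygons are known through SLE and the null-state equations; see [CN], [D], [KP], [FSKZ]. Our proof uses neither.

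The relation between braiding and discrete holomorphy is familiar in the theory of integrable models [IWWZ], [Fe], and so is the action of the modular group on four-point conformal blocks (see [MSZ]). Further modular properties of crossing formulas appear in [DK] and [St], and Pinson's formulas [P] concern ordinary percolation on a torus. To our knowledge, the identity (3), the convergence for arbitrarily many bulk points, and the characterization in Theorem 1 are new.

Sections 2 and 3 define the model and the bracket, and prove an exact lattice identity. Section 4 reviews the Knizhnik–Zamolodchikov equation and determines its monodromy in the case we need. In Section 5 we show that braid symmetry characterizes the crossing probabilities. Section 6 contains the passage to the limit, and Section 7 returns to the modular group. Section 8 discusses what remains open.

## 2. Crossing Probabilities and Disorders

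Site percolation on the triangular lattice is a fair black and white coloring of the faces of a hexagonal lattice, whose mesh we call $\delta$. We consider two kinds of surface $S$.

**(A)** A *flat sphere*. This is either a sphere glued from finitely many equilateral triangles, carrying the graphs dual to its regular subdivisions, or the quotient of a torus described below. Away from finitely many cone points, the graph is hexagonal.

**(B)** A closed Jordan domain in the plane or in a flat sphere. Its boundary is piecewise smooth, has no cusps and avoids the cone points. The graph consists of the edges of the largest connected set of faces contained in $S$.

Cone points and corners will be called singular points. We regard midpoints of edges as additional vertices. Choose $2n$ distinct midpoints, the *disorders*. A *configuration* is a set $\xi$ of half-edges with odd degree at the disorders and even degree elsewhere. It consists of $n$ simple arcs joining the disorders in pairs, together with closed loops, all disjoint. We choose $\xi$ uniformly.

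The configurations form a coset of the cycle space over $\mathbb Z/2$, so their number does not depend on the disorders. Their law is invariant under adding the boundary of a face. Hence, in any disc free of disorders, $\xi$ is the set of interfaces of ordinary percolation.

If all disorders are on the boundary, $\xi$ is the set of interfaces for percolation with alternating colors on the $2n$ boundary arcs. The arcs of $\xi$ then define a noncrossing matching of the disorders, which records which sides are connected. The probabilities of these matchings are the *crossing probabilities* of the polygon.

Now let $\Lambda\subset2\mathbb Z[\zeta]$ be a lattice, and put the sites $\frac12+\mathbb Z[\zeta]$ on the torus $\mathbb C/N\Lambda$. The map $z\mapsto-z$ fixes no site, and its four fixed points are midpoints of edges. By *antisymmetric percolation* we mean a uniform coloring that is reversed by this map. The quotient, scaled by $1/N$, is a flat sphere with four cone points. The interfaces project to a configuration with a disorder at each cone point. If the quotient has $m$ faces, there are $2^m$ colorings and $2^{m-1}$ configurations, and the projection is two-to-one. The projected configuration is therefore uniform.

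Finally we fix a point $o$, not a disorder, and a conformal map $\varphi$ with $\varphi(o)=\infty$. In case (A), $o$ is a regular point lying on none of the graphs, and $\varphi$ maps $S\setminus\{o\}$ onto $\mathbb C$. In case (B), $o$ is on the boundary, and $\varphi$ maps $S\setminus\{o\}$ onto the closure of the upper half-plane $\mathbb H$. All diagrams are drawn in the $\varphi$-plane.

## 3. The Bracket of a Configuration

Let $V$ be the complex vector space whose basis is the set of noncrossing matchings of $1,\dots,2n$. The operator $e_i$ joins $i$ to $i+1$ and joins their former partners to each other. It fixes a matching in which $i$ and $i+1$ are already joined. We have
$$e_i^2=e_i,\qquad e_ie_{i\pm1}e_i=e_i,\qquad e_ie_j=e_je_i\quad(|i-j|>1). \tag{4}$$
These relations define the Temperley–Lieb algebra with loop weight $1$, and $V$ is isomorphic to its left ideal generated by $e_1e_3\cdots e_{2n-1}$ (see [KL]). The operators
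$$b_i=\zeta+\bar\zeta\,e_i$$
give the Jones representation of the braid group. Since $\zeta+\bar\zeta=1$, they preserve the sum of the coefficients of a vector.

A *system of tails* for $2n$ distinct points of $\mathbb C$ consists of disjoint simple curves, one starting at each point, which eventually descend vertically to infinity. We number the points $z_1,\dots,z_{2n}$ by the left-to-right order of the ends of their tails. Point sets together with an isotopy class of tails form the universal cover $\mathcal C$ of the configuration space. The *chamber* is the subset of real points $x_1<\dots<x_{2n}$ with vertical tails. Let $\sigma_i$ be the deck transformation which, on the chamber, exchanges $x_i$ and $x_{i+1}$ by a counterclockwise half-turn, dragging their tails.

Attach a system of tails $c\in\mathcal C$ to the disorders, and let the tails pass *over* $\xi$. The result is a tangle diagram with $2n$ ends. Each crossing has two smoothings. Give the weight $\bar\zeta$ to the one in which a traveller on the upper strand turns left, and the weight $\zeta$ to the other. Summing over all smoothings and erasing closed loops gives the *bracket* $\langle\xi\rangle_c\in V$. Its coefficients have sum $1$.

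This is Kauffman's bracket [Ka]. Its loop value is $-\zeta^2-\zeta^{-2}=1$ and its framing factor is $-\zeta^{\pm3}=1$, so it is invariant under all three Reidemeister moves. A closed loop of $\xi$ can be shrunk underneath the rest of the diagram. The bracket therefore depends only on the isotopy class of the arcs, and winding of an arc about its own endpoint has no effect. For boundary disorders with vertical tails, the bracket is the matching itself.

Replacing $c$ by $\sigma_ic$ inserts one crossing at the bottom of the diagram, in which the strand going to position $i+1$ is on top. Thus, for every configuration,
$$\langle\xi\rangle_{\sigma_ic}=b_i\langle\xi\rangle_c. \tag{5}$$

We study $F_\delta(c)=\mathbb E\langle\xi\rangle_c$. Points of $S$ are replaced here by nearest midpoints, and points of $\partial S$ by nearest boundary midpoints.

**Lemma 1.** *Fix all disorders but one. Let $v$ be a vertex near which the graph is hexagonal, with no fixed disorder on its three edges. Let $m_0,m_1,m_2$ be the midpoints of these edges in counterclockwise order. Then, as a function of the remaining disorder, with its tail moved continuously,*
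$$F_\delta(m_0)+\zeta^2F_\delta(m_1)+\zeta^4F_\delta(m_2)=0. \tag{6}$$

*Proof.* As in [KS], fix the configuration outside the three half-edges at $v$. By parity, either one or three strands arrive at the points $m_j$ from outside. For each $j$ there is exactly one completion $\xi_j$ with a disorder at $m_j$.

If one strand arrives, the three diagrams are isotopic, and their contributions cancel because $1+\zeta^2+\zeta^4=0$.

If three strands arrive, then in $\xi_j$ the tail is joined to strand $j$ and the other two strands are joined to each other. We may let the tail leave between strands $1$ and $2$. Then $\xi_1$ and $\xi_2$ have no crossing near $v$, while $\xi_0$ has one. Its left smoothing is $\xi_1$ and its right smoothing is $\xi_2$. Hence $\langle\xi_0\rangle=\bar\zeta\langle\xi_1\rangle+\zeta\langle\xi_2\rangle$. This is the required relation, since $\zeta^2=-\bar\zeta$ and $\zeta^4=-\zeta$. ∎

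The points $m_j$ are the midpoints of the sides of a lattice triangle. Equation (6) says that the midpoint rule for $\oint F_\delta\,dz$ around this triangle gives zero. In this sense the discrete Cauchy theorem is the skein relation.

## 4. Review of the Knizhnik–Zamolodchikov Equation

Let $W\subset(\mathbb C^2)^{\otimes2n}$ be the space of $SL_2$-invariant tensors, with its standard bilinear form. It has the same dimension as $V$. By Schur–Weyl duality it is an irreducible representation of the symmetric group, and it occurs exactly once in $(\mathbb C^2)^{\otimes2n}$.

Write $s_{ij}$ for the transpositions, $s_i=s_{i,i+1}$, and $R_{ij}=(2s_{ij}-1)/3$. In terms of spin operators, $s_{ij}=\frac12+2\mathbf S_i\cdot\mathbf S_j$. This gives, on $W$,
$$\sum_{j\ne i}R_{ij}=-1,\qquad (R_{1j}+R_{2j})w=0\quad\text{if } s_1w=-w,\ j\ge3. \tag{7}$$
The Knizhnik–Zamolodchikov system
$$\frac{\partial\psi}{\partial z_i}=\sum_{j\ne i}\frac{R_{ij}}{z_i-z_j}\,\psi \tag{8}$$
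is integrable [EFK]. Let $U=U_n$ be its space of solutions $\psi:\mathcal C\to W$. Evaluation at any point is an isomorphism $U\to W$. By (7), $z_i\psi$ is holomorphic at $z_i=\infty$. The operators $(B_i\psi)(c)=s_i\psi(\sigma_ic)$ act on $U$ and satisfy the braid relations.

Let $u=z_{i+1}-z_i$ tend to zero from the chamber. The eigenvalues $\frac13$ and $-1$ of $R_{i,i+1}$ do not differ by an integer, so every solution has a unique decomposition
$$\psi=u^{1/3}h_++u^{-1}h_- \tag{9}$$
with $h_\pm$ holomorphic. Each summand is a solution and is determined by its leading coefficient $h_\pm|_{u=0}$, which lies in the $\pm1$ eigenspace of $s_i$. Therefore $B_i$ multiplies the first summand by $\zeta$ and fixes the second. In other words $B_i=\zeta+\bar\zeta E_i$, where $E_i$ is the projection onto the second summand. The $E_i$ preserve the solutions that are real on the chamber.

The $E_i$ satisfy (4). This is classical [TK], [Ko], and we recall why no genericity assumption is needed. Replace $R_{ij}$ by $ks_{ij}$; for $k=\frac23$ this only multiplies the solutions by a power of $\prod_{i<j}(z_j-z_i)$. For the new system put $\theta_i=e^{\pi ik}-B_i$ and $d=2\cos\pi k$, so that $\theta_i^2=d\theta_i$. The braid relation gives
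$$\Theta:=\theta_i\theta_{i+1}\theta_i-\theta_i=\theta_{i+1}\theta_i\theta_{i+1}-\theta_{i+1},\qquad\Theta^2=d(d^2-1)\Theta .$$
At $k=0$, $\Theta$ is the antisymmetrizer on three copies of $\mathbb C^2$, which is zero. An idempotent close to zero vanishes, so $\Theta=0$ for small $k$, and by analyticity for all $k$. At $k=\frac23$ we have $\theta_i=-E_i$, and (4) follows.

At loop weight $1$ the Temperley–Lieb algebra is in general not semisimple, so we still have to identify the module $U$.

**Lemma 2.** *There is a holomorphic family of isomorphisms $\Psi(c):W\to V$, $c\in\mathcal C$, which is real on the chamber, whose rows solve (8), and which satisfies*
$$\Psi(\sigma_ic)=b_i\,\Psi(c)\,s_i. \tag{10}$$

*Proof.* Put $E=E_1E_3\cdots E_{2n-1}$. We first show by induction that $E$ has rank one and annihilates no nonzero submodule of $U$. For $n=1$ this is clear, since $U$ is one-dimensional and $E_1=1$.

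For $n>1$, let $L\psi=h_-|_{u=0}$ in (9) with $i=1$. The $-1$ eigenspace of $s_1$ is the space $W$ for $n-1$. By the second identity in (7), $L\psi$ is independent of $z_1=z_2$ and solves (8) in $z_3,\dots,z_{2n}$. Thus $L$ is an isomorphism from $E_1U_n$ to $U_{n-1}$, and it carries $E_{j+2}$ to $E_j$. This proves the assertion about the rank.

Let $U'$ be a submodule with $EU'=0$. The induction hypothesis, applied to $L(E_1U')$, gives $E_1U'=0$. By (4), every $E_i$ then vanishes on $U'$. For $\psi\in U'$, the function
$$h=\psi\prod_{i<j}(z_j-z_i)^{-1/3}$$
satisfies $h(\sigma_ic)=s_ih(c)$, so it is a single-valued function of $(z_1,\dots,z_{2n})$. By (9) it is holomorphic across the diagonals. As a function of $z_{2n}$ it is entire and tends to zero at infinity. Hence $\psi=0$.

Now let the algebra act on $U^*$ by the transposes of the $E_i$, and choose a real functional $\ell\ne0$ with $\ell\circ E=\ell$. The description of $V$ as a left ideal gives a module map $\iota:V\to U^*$ whose image is generated by $\ell$. The annihilator of this image is a submodule of $U$ contained in $\ker\ell=\ker E$, so it is zero. Thus $\iota$ is onto, and by dimension it is an isomorphism. Define $\Psi(c)w$ as the preimage under $\iota$ of the functional $\psi\mapsto(\psi(c),w)$. The stated properties follow from the definitions. ∎

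## 5. A Characterization by Braid Symmetry

Let $p_0(z)$ be the orthogonal projection of $\bigotimes_i(1,z_i)$ onto $W$. It is affine in each variable and equivariant under permutations. The polynomials that are affine in each variable form the representation $(\mathbb C^2)^{\otimes2n}$, so every $W$-valued polynomial with these two properties is a multiple of $p_0$. Contractions such as $\Psi p_0$ are known from quantum Hamiltonian reduction [FGPP]. Here this one is forced by symmetry.

**Theorem 1.** *Let $f$ be a $V$-valued function on the chamber such that*

*(i) the coefficients of $f$ are real;*

*(ii) for all $y_1<\dots<y_{2n-1}$ there is a bounded holomorphic function $G:\mathbb H\to V$, continuous up to the real axis except at the $y_j$, with*
$$G(x)=b_{2n-1}\cdots b_k\,f(y_1,\dots,y_{k-1},x,y_k,\dots,y_{2n-1})\qquad(y_{k-1}<x<y_k) \tag{11}$$
*for $1\le k\le2n$. Here $y_0=-\infty$, $y_{2n}=\infty$, and the product is empty for $k=2n$.*

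*Then $f$ is a constant multiple of $\Psi p_0$.*

*Proof.* Put $p=\Psi^{-1}f$ on the chamber, and extend $p$ equivariantly under permutations to all tuples of distinct real numbers. By (i), $p$ is real.

Fix the $y_j$. Continue $\Psi(y_1,\dots,y_{2n-1},z)$ from $z>y_{2n-1}$ into $\mathbb H$, and set $H=\Psi^{-1}G$. Moving $z$ through $\mathbb H$ to a point $x\in(y_{k-1},y_k)$ leads to the point $\sigma_{2n-1}\cdots\sigma_kc$ of $\mathcal C$, where $c$ is the ordered tuple in (11). By (10) and (11),
$$H(x)=s_{2n-1}\cdots s_k\,p(c)=p(y_1,\dots,y_{2n-1},x).$$
So $H$ is real on the real axis and extends by reflection to $\mathbb C\setminus\{y_j\}$.

The local exponents of (8) give $\Psi^{-1}=O(|z-y_j|^{-1/3})$ at $y_j$, and (7) gives $\Psi^{-1}=O(|z|)$ at infinity. Since $G$ is bounded, the singularities of $H$ are removable and $H$ is affine.

Thus $p$ is affine in its last variable, and by equivariance in every variable. Linear interpolation in one variable after another shows that $p$ is a polynomial. It is therefore a multiple of $p_0$. ∎

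This plays the role of Theorem 1 of [KZ] for a polygon with any even number of sides. Its hypotheses involve no differential equation, and conformal invariance is not assumed.

## 6. The Scaling Limit

We can now state the main result.

**Theorem 2.** *There is a constant multiple $\mathcal Z:\mathcal C\to V$ of $\Psi p_0$ with the following property. Let $S$ be any surface of type (A) or (B). Take any $2n$ distinct points of $S\setminus\{o\}$, and let $c\in\mathcal C$ consist of their images under $\varphi$ with any system of tails. Then*
$$\lim_{\delta\to0}\mathbb E\langle\xi\rangle_c=\mathcal Z(c). \tag{12}$$
*Moreover:*

*(a) on the chamber, the coefficients of $\mathcal Z$ are the limiting crossing probabilities;*

*(b) $\mathcal Z(\sigma_ic)=b_i\mathcal Z(c)$;*

*(c) $\mathcal Z$ is Möbius invariant, that is, $\sum_iz_i^k\,\partial\mathcal Z/\partial z_i=0$ for $k=0,1,2$.*

The bracket is unbounded when several disorders are in the bulk, so the proof needs a moment estimate as well as a continuity estimate. The only facts about percolation that we use are the BK inequality and the following consequence of the Russo–Seymour–Welsh estimates (see [We]). In a fair coloring, an annulus of radii $r<R$ has a monochromatic crossing with probability at most $C(r/R)^a$, for some $a>0$. This also holds in a cone or a sector. Below, a *strand* is a subarc of an arc or loop of $\xi$.

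**Lemma 3.** *(a) Consider an annulus of radii $\delta\le r<R$, with $R$ small, which contains no disorder but may surround some. The probability that three disjoint strands cross it is at most $C(r/R)^a$, for some $a>0$.*

*(b) $\mathbb E\|\langle\xi\rangle_c\|^2$ is bounded uniformly for small $\delta$ and for $c$ in a compact set. For a flat sphere, the bound remains uniform if a small disc about $o$ is removed.*

*Proof.* (a) After passing to a subannulus and decreasing $a$, we may assume that the annulus is planar, or is centered at a cone point, or is a sector centered on the boundary. In the last case it has a well-defined coloring, and a monochromatic crossing lies between two consecutive strands.

In the other cases the colors may be exchanged on going around. Examine the edges leaving the inner rim in counterclockwise order. Follow each strand found until it returns to the inner rim or reaches the outer one, and stop at the first crossing strand $\gamma_1$. The annulus cut along $\gamma_1$ has a well-defined coloring, and the faces not touched by the exploration have independent fair colors.

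Suppose there are two further crossing strands, and let $\gamma_2,\gamma_3$ be the next ones counterclockwise. No face in the sector between them has been touched. The faces lining $\gamma_2$ in this sector form a monochromatic crossing, and this has conditional probability at most $C(r/R)^a$.

(b) Call the disorders and $o$ marked points, and let $\rho$ be small compared with their mutual distances. Locally in $c$, we may take the parts of the tails inside $S$ to consist of a bounded number of geodesic segments. Let $M$ be the largest number of non-overlapping strands of diameter at least $\rho$. We claim that
$$\|\langle\xi\rangle_c\|\le C^{M+1}. \tag{13}$$

Whenever an arc comes within $2\rho$ of a marked point, cut out its whole passage through the disc of radius $4\rho$ about that point. Cut the rest of the arcs into pieces of diameter at most $\rho$. This can be done with $O(M+1)$ pieces in all.

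A passage of the first kind is either a simple cross-cut of the disc or a simple curve ending at its center. In the punctured disc it is homotopic to an arc of the circle or to a radius. A piece of the second kind lies in a disc without marked points. So every piece is homotopic to a path meeting the tails a bounded number of times. By the bigon criterion [FM, §1.2], disjoint simple arcs can be moved by an isotopy so as to minimize their intersections with the tails within their homotopy classes. We obtain a diagram with $O(M+1)$ crossings, which proves (13).

It remains to show that $M$ has exponential moments of all orders, uniformly in $\delta$. A strand of diameter $\rho$ crosses one of a bounded number of small annuli whose outer discs contain no marked or singular point and meet $\partial S$ in at most one arc. In such a disc $\xi$ comes from a coloring, in which we take the exterior of $S$ to be white. Then $k$ crossing strands give at least $k/2$ disjoint black crossings. It is therefore enough to bound the maximal number $Y$ of disjoint black crossings of a fixed annulus in ordinary percolation.

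For this we follow Aizenman [A]. Divide the annulus into $J$ concentric rings. Cover the middle circle of each ring by the inner discs of $O(J)$ small annuli, of size comparable to $1/J$ and with a fixed large ratio of radii. Their crossing numbers $Y_i$ satisfy $JY\le\sum Y_i$. By the BK inequality the $Y_i$ have uniformly geometric tails. They can be split into a bounded number of independent families, so Hölder's inequality gives $\mathbb Ee^{tJY}\le C^{J^2}$, with $t>0$ independent of $J$. Since $J$ is arbitrary, all exponential moments are bounded.

None of the annuli used comes close to $o$, which gives the last assertion. ∎

*Proof of Theorem 2.* We first let $S$ be of type (B).

*Compactness.* Move one disorder by a distance at most $\varepsilon$, where $\varepsilon\ge\delta$. Adding a short lattice path modulo $2$ couples the two uniform configurations so that they agree outside a disc of radius $C\varepsilon$. Surround this by a disc $B$ of fixed radius containing no other disorder.

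Suppose that only one strand crosses the annulus between the two discs. Then only the final passage in $B$ of the arc ending at this disorder has changed. All other passages of arcs through $B$ are cross-cuts that miss the small disc. The old and new final passages lie in the same simply connected component of the complement of these cross-cuts. The two systems of arcs are therefore isotopic and have the same bracket.

By Lemma 3 and the Cauchy–Schwarz inequality, $F_\delta$ changes by $O(\varepsilon^{a/2})$. Hence every sequence $\delta\to0$ has a subsequence along which $F_\delta$ converges locally uniformly to a continuous function $F$, defined on the part of $\mathcal C$ lying over $\overline{\mathbb H}$.

*Holomorphy.* Fix all points but one; the fixed points may be on the boundary. Sum (6) over the lattice triangles filling a small equilateral triangle in a flat chart, and pass to the limit. We obtain $\oint F\,dz=0$ for all such triangles, so $F$ is holomorphic in the remaining point by Morera's theorem. Cone points are removable singularities because $F$ is continuous.

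*Boundary points.* Let $f$ be the restriction of $F$ to the chamber. Its coefficients are probabilities, so it satisfies (i) of Theorem 1. For (ii), take $G(z)=F(y_1,\dots,y_{2n-1},z)$. Equation (11) follows from (5).

To see that $G$ is bounded, slide the disorder $z$ along its arc to a boundary point next to the other end of that arc. This does not change the bracket, and shows that it equals $b_{2n-1}\cdots b_k\mu$ for some $k$ and some matching $\mu$. There are only finitely many such vectors.

Theorem 1 now gives $f=C\,\Psi p_0$. The coefficients of $f$ have sum $1$, so $C$ depends neither on the subsequence nor on $S$ and $\varphi$. Put $\mathcal Z=C\,\Psi p_0$. This proves (a), and (b) follows from (10). Composing $\varphi$ with a real Möbius map close to the identity does not change any crossing probability. This gives (c) on the chamber, and hence everywhere.

*Bulk points.* The difference $F-\mathcal Z$ vanishes on the chamber. A function that is holomorphic in a half-disc and tends to zero on its diameter is zero. Applying this to each variable in turn, we find that $F=\mathcal Z$ on an open set. The part of $\mathcal C$ over $\mathbb H$ is connected, so $F=\mathcal Z$ there, and by continuity also over $\overline{\mathbb H}$. All subsequential limits agree, which proves (12) for type (B). By (c), it holds equally for conformal maps onto round discs.

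*Spheres.* Let $S$ be of type (A), and remove the open disc of radius $\varepsilon$ about $o$. The resulting surface $S_\varepsilon$ is of type (B). The configurations on $S$ and $S_\varepsilon$ have the same law outside the disc of radius $2\varepsilon$. Indeed, the graph inside that disc is connected in both cases, so both restrictions are uniform among the sets with the prescribed parities. Couple the configurations so that they agree there.

Except on an event of probability $O(\varepsilon^a)$, no strand joins this disc to a fixed larger circle about $o$, and then the arcs coincide. By Lemma 3(b), the expected brackets differ by $O(\varepsilon^{a/2})$. The domains $\varphi(S_\varepsilon)$ exhaust $\mathbb C$, so their Riemann maps onto round discs, normalized to be tangent to the identity at $0$, converge to the identity. Letting $\delta\to0$ and then $\varepsilon\to0$ proves (12). ∎

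## 7. Modular Symbols

We now take $n=2$. The space $V$ has the basis $\alpha=\{12,34\}$, $\beta=\{14,23\}$.

The double cover of the sphere branched at four points is a torus. On the chamber, let $\omega_1$ and $\omega_2$ be its periods along the curves over $[x_1,x_2]$ and $[x_2,x_3]$, with signs chosen so that $\tau=\omega_2/\omega_1\in\mathbb H$. Then $\tau=ir$, where $r$ is the aspect ratio of the rectangle whose vertical sides correspond to $[x_1,x_2]$ and $[x_3,x_4]$. The matching $\beta$ is the horizontal crossing event.

Continue the periods over $\mathcal C$. The map $\tau:\mathcal C\to\mathbb H$ is a fibration whose fibers are connected and are locally Möbius orbits. By Theorem 2(c),
$$\mathcal Z=(1-P(\tau))\,\alpha+P(\tau)\,\beta$$
for a holomorphic function $P$ on $\mathbb H$.

As $z_2-z_1\to0$, the quantity $e^{\pi i\tau}$ is asymptotically proportional to $z_2-z_1$. Hence $\sigma_1$ acts by $\tau\to\tau+1$. Since $b_1\alpha=\alpha$ and $b_1\beta=\bar\zeta\alpha+\zeta\beta$, the exact lattice identity (5) becomes
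$$P(\tau+1)=\zeta\,P(\tau).$$
This is the origin of the second equation in (2): **the transformation $\tau\to\tau+1$ exchanges two corners of the rectangle by moving them around each other.**

The function $\mathcal Z$ stays bounded as $z_2\to z_1$. Indeed, in (9) the vector $h_-$ is antisymmetric at $u=0$ while $p_0$ is symmetric there, so the pole cancels in $\Psi p_0$. Therefore $P(\tau)$ is $e^{\pi i\tau/3}$ times a power series in $e^{2\pi i\tau}$. Also $P(ir)+P(i/r)=1$, because a cyclic relabeling of the corners exchanges $\alpha$ and $\beta$.

Theorem 1 of [KZ] states that a function $g(r)$ which equals a positive power of $e^{-\pi r}$ times a power series in $e^{-2\pi r}$, and which satisfies $g(r)+g(1/r)=1$, is Cardy's function. Its hypotheses have now been derived from the lattice model, and we conclude that $P=\Pi$.

Since $\eta^4$ is a cusp form, the integral (1) converges at every cusp, and (2) remains valid there. Starting from $\Pi(\infty)=0$, these equations compute $\Pi(s)\in\mathbb Z[\zeta]$ from the continued fraction of $s$. For example, $\Pi(0)=1$ and $\Pi(k)=\zeta^k$ for integers $k$.

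An arc joining two of the branch points lifts to a noncontractible simple closed curve on the torus. The two arcs of a configuration lift to disjoint curves, which therefore have the same primitive homology class $\pm(b\omega_2-a\omega_1)$. We call $s=a/b$ the *slope* of the configuration. A change of basis acts on $s$ and on $\tau$ by the same element of $PSL_2(\mathbb Z)$. In antisymmetric percolation, the two curves are the interfaces through the half-periods.

**Theorem 3.** *Let $\omega_1,\omega_2\in2\mathbb Z[\zeta]$, with $\tau=\omega_2/\omega_1\in\mathbb H$. Let $s_N$ be the slope of antisymmetric percolation on $\mathbb C/N(\mathbb Z\omega_1+\mathbb Z\omega_2)$. Then*
$$\lim_{N\to\infty}\mathbb E\,[\Pi(s_N)]=\Pi(\tau).$$
*Equivalently, $\mathbb E\int_\tau^{s_N}\eta(w)^4\,dw\to0$.*

*Proof.* We claim that for every configuration and every system of tails $c$,
$$\langle\xi\rangle_c=(1-\Pi(s))\,\alpha+\Pi(s)\,\beta, \tag{14}$$
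where $s$ is the slope in the basis determined by $c$.

For a given $\xi$, we can choose tails that do not cross its arcs and for which the matching is $\alpha$. Then $s=\infty$, and both sides of (14) equal $\alpha$. Any other system of tails is obtained from this one by the transformations $\sigma_i^{\pm1}$. Under $\sigma_i$, the left side is multiplied by $b_i$, by (5). So is the right side, by Theorem 2(b) extended to the cusps. This proves (14).

Now take expectations and apply Theorem 2 to the quotient sphere, with the disorders at its four cone points. This gives the assertion for one basis of the period lattice. By (2), a change of basis acts on both sides by the same affine map, so the assertion holds for every positively oriented basis. ∎

The moduli allowed in Theorem 3 are all points of $\mathbb Q(\sqrt{-3})\cap\mathbb H$. They are dense, so the percolation averages determine $\Pi$ on the whole upper half-plane.

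## 8. Discussion

**a.** Theorem 2 shows why the modular group cannot be seen in the rectangle alone. While the endpoints of the interfaces stay on the boundary, they cannot pass around one another. Once they may enter the bulk, the crossing probability becomes the boundary value of a holomorphic function on which braids act. Shearing the rectangle into a parallelogram keeps the four points on the boundary and their cross-ratio real. This is why, as noted in [KZ], it does not produce the analytic continuation.

**b.** For $n>2$, the configurations on a flat sphere are the interfaces of antisymmetric percolation on a hyperelliptic surface of genus $n-1$. The braid group replaces the modular group, and the bracket replaces the modular symbol. In each case Theorem 2 determines a Catalan number of linear statistics of the isotopy class of the arcs. It does not determine the whole law of this class.

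**c.** We have not treated Watts's horizontal-vertical crossing probability, which gives the second-order modular form of [KZ], nor the SLE analogues with $\kappa\ne6$. Lemma 1 is also special to the hexagonal lattice. On the other hand, Theorem 1 makes no reference to a lattice, and (5) is purely topological. To extend Theorem 2 to another percolation model satisfying the estimates of Lemma 3, the essential task would be to prove that the limits of the expected bracket are holomorphic.
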